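# TYPE-DEFINABLE GROUPS IN SIMPLE THEORIES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. A type-definable group in a simple theory need not be an intersection of definable groups. We construct a simple theory with a definable group $G$ such that $G^0=G$ and $G/G^{00}$ is the circle. We also construct a simple theory with a type-definable group which, even up to commensurability, embeds in no definable group. The first phenomenon cannot occur in finite weight or in a one-based theory.

## INTRODUCTION

Call a group $\bigcap$-*definable* if it is an intersection of definable groups. Every type-definable group in a stable theory is $\bigcap$-definable [H1]. Wagner extended this to supersimple theories [W1, Theorem 4.4], and to subgroups type-definable over a finite set in a small theory [W1, Lemma 2.3] (see also [Mi]). He left the case of an arbitrary simple theory open. A special case is the question whether $G^{00}_A=G^0_A$ for a definable group $G$. For low theories this follows from the work of Buechler [Bu] and Shami [Sh].

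The problem is related to elimination of hyperimaginaries, which holds in supersimple theories [BPW]. Chernikov [Ch] has recently found a one-based simple theory where elimination fails and Lascar strong types differ from strong types. This does not decide the question for groups. The known transfer [GN] goes from groups to strong types, and we shall see that $G^{00}_A=G^0_A$ in every one-based simple theory.

We shall prove the following.

1. There is a countable simple theory with a definable abelian group $G$ such that $G^0_A=G$ and $G/G^{00}_A\cong\mathbb R/\mathbb Z$ for every small $A$ (Theorem 6.2).
2. There is a countable simple theory with a type-definable abelian group $H$ such that no type-definable group commensurable with $H$ embeds definably in a definable group (Theorem 6.3).
3. If a definable group in a simple theory has a generic type of finite weight, or if the theory is one-based, then its type-definable subgroups of bounded index are $\bigcap$-definable (Theorem 7.3).

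Thus Wagner's theorem fails for simple theories. It cannot be repaired by passing to a commensurable group, nor by asking only for a definable supergroup.

Analogues of the first example are known in continuous logic; compare the additive characters of [H2]. The difficulty is to obtain a first-order theory. Our general plan is also that of [Ch]: encode real numbers by discrete approximations, allow larger errors in exceptional positions, and get a model completion by showing that realizability is an open condition. The exceptional positions in [Ch] are given by unary functions. In a vector space we shall use a free family of affine subspaces instead, together with a convexity argument. The resulting closure operator resembles that of a generic independent set [BV].

Theories may be many-sorted, and "definable" allows parameters and imaginaries. We refer to [KP, Pi, W2] for simplicity and generic types.

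## 1. GAUGES

All vector spaces are over $\mathbb Q$. The two theories will be built simultaneously. They depend on a parameter $d\in\{1,2\}$, which is fixed until the end of Section 5.

**Definition 1.1.** A *gauge* on $V$ is a map $p:V\to\mathbb R$ which is linear if $d=1$, and a non-negative quadratic form if $d=2$. The latter means that $p(v)=\langle v,v\rangle\ge0$ for a symmetric $\mathbb Q$-bilinear map $V\times V\to\mathbb R$.

So $p(qv)=q^dp(v)$. The gauges on $V$ form a closed convex set $P(V)\subseteq\mathbb R^V$, and $P(\mathbb Q^n)$ is either $\mathbb R^n$ or the cone of positive semidefinite matrices. In particular, the gauges on $\mathbb Q^n$ whose values on the basis lie in given compact intervals form a compact set. Gauges pull back along linear maps. A gauge vanishing on a subspace factors through the quotient.

**Lemma 1.2.** *If $W\subseteq V$ are finite-dimensional, the restriction map $P(V)\to P(W)$ is open.*

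*Proof.* This is clear for $d=1$. For $d=2$, extend a basis of $W$ to one of $V$. Let $p\in P(V)$ have Gram matrix $\Gamma$ on $W$. Represent the basis of $V$ in a Euclidean space so that the basis of $W$ is given by the columns of $\Gamma^{1/2}$. If $\Gamma'\in P(W)$ is close to $\Gamma$, replace these by the columns of $\Gamma'^{1/2}$ and keep the other vectors. Since the square root is continuous, this gives an extension of $\Gamma'$ close to $p$. □

Let $B$ and $C$ be subspaces of $(V,p)$ containing $A$. If $d=2$, we map $V$ to its Hilbert space completion. We call $B$ and $C$ *orthogonal over* $A$ if the projection of every $b\in B$ to the closed span of $C$ lies in the closed span of $A$. If $d=1$, we regard them as always orthogonal. The following is elementary Hilbert space geometry, and trivial for $d=1$.

**Fact 1.3.**

1. *Orthogonality over $A$ is symmetric and passes to directed unions.*
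2. *Let $A\subseteq B$ and $A\subseteq C\subseteq D$. Then $B,D$ are orthogonal over $A$ iff $B,C$ are orthogonal over $A$ and $B+C,D$ are orthogonal over $C$.*
3. *Given $C$, there are countable subspaces $C_v\subseteq C$ for $v\in V$, such that any subspace $B$ containing $C_v$ for all $v\in B$ is orthogonal to $C$ over $B\cap C$.*
4. *Gauges on $B$ and $C$ which agree on $A$ have a unique common extension to $B\oplus_AC$ making $B$ and $C$ orthogonal over $A$.*

For a finite non-empty $S\subset\omega$, let $(e_k:k\in S)$ be the basis of $\mathbb Q^S$, and let $D_S\subseteq\mathbb Q^S$ consist of the vectors with coordinate sum zero. A family $(u_k:k\in S)$ in $V$ induces the linear map $e_k\mapsto u_k$. Pullbacks to $\mathbb Q^S$ and $D_S$ are taken along this map.

**Lemma 1.4.** *Let $p$ be a gauge on $V=W\oplus\mathbb Qe$. For $k\in S$, let $u_k\in e+W$ and let $O_k$ be an open interval with $p(u_k)\in\overline{O_k}$. Suppose the pullback of $p$ to $D_S$ extends to a gauge $p'$ on $\mathbb Q^S$ with $p'(e_k)\in O_k$ for all $k\in S$. Then $p$ is a limit of gauges $\tilde p$ on $V$ which agree with $p$ on $W$ and satisfy $\tilde p(u_k)\in O_k$ for all $k\in S$.*

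*Proof.* The kernel of $\mathbb Q^S\to V$ is contained in $D_S$, so $p'$ vanishes on it. Hence $p'$ induces a gauge on the span $V'$ of the $u_k$, which agrees with $p$ on $V'\cap W$. By Fact 1.3(4), it extends to a gauge $p''$ on $V$ agreeing with $p$ on $W$. Take $\tilde p=(1-t)p+tp''$ for small $t>0$. □

## 2. STARS

**Definition 2.1.** A *configuration* $A$ consists of a vector space $V(A)$, a possibly empty set $Z(A)$ of *stars*, and maps $F_k:Z(A)\to V(A)$ for $k<\omega$. If $F_k(z)\neq0$, we call $k$ a *slot* and $F_k(z)$ a *vertex* of $z$.

A *pattern* is a non-empty tuple $\pi=(\pi_1,\dots,\pi_n)$ of finitely supported functions $\omega\to\mathbb Q$, each of non-zero *weight* $\sum_k\pi_i(k)$. A $\pi$-*decomposition* of a vector $v$ is a tuple $(z_1,\dots,z_n)$ of distinct stars such that the support of $\pi_i$ consists of slots of $z_i$ for each $i$, and
$$v=\sum_{i}\sum_k\pi_i(k)F_k(z_i).$$

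A configuration is *free* if $0$ has no decomposition. A subconfiguration $A$ of $B$ is *closed*, written $A\le B$, if every decomposition in $B$ of a vector of $A$ has all its stars in $A$.

Equivalently, $A\le B$ iff no vector of $A$ has a decomposition by stars outside $A$. Freeness says that points chosen in the affine hulls of the vertices of distinct stars are linearly independent.

The relation $\le$ is transitive, and closed subconfigurations are preserved under intersections and directed unions. A configuration is free iff its zero subconfiguration is closed. We write $B+C$ for $(V(B)+V(C),\,Z(B)\cup Z(C))$.

**Lemma 2.2.** *Let $A\le B$.*

1. *For any pattern $\pi$ and $v\in V(B)$, only finitely many tuples of stars outside $A$ are $\pi$-decompositions of elements of $v+V(A)$.*
2. *Suppose $V(B)/V(A)$ is finite-dimensional. Then only finitely many stars outside $A$ have a vertex. If there is one, there are such a star $z$ and a linear map $\lambda:V(B)\to\mathbb Q$ which is $1$ on the vertices of $z$, and vanishes on $V(A)$ and on the vertices of all other stars.*

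*Proof.* (1) Given infinitely many such tuples, we may assume each coordinate is constant or injective on the family. There are then two distinct tuples $\bar z,\bar z'$ such that $z_i=z'_j$ only if $i=j$. Subtracting the two sums gives a decomposition of a vector of $A$ by stars outside $A$, a contradiction.

(2) Vertices of distinct stars outside $A$ are linearly independent over $V(A)$. This gives the first assertion.

Consider the vector space of formal linear combinations of the vertices of these stars, indexed by star and slot, whose value lies in $V(A)$. Each star $z$ gives a linear form $w_z$ on this space, namely the sum of the coefficients belonging to $z$. If no $w_z$ vanished identically, then some combination would have all $w_z$ non-zero, since $\mathbb Q$ is infinite. This contradicts $A\le B$. So some $w_z$ is zero, which says precisely that the prescribed values of $\lambda$ are consistent. □

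In particular, in a free configuration a vector has only finitely many decompositions of each pattern. Every set $X$ is therefore contained in a smallest closed subconfiguration $\operatorname{cl}(X)$, of size at most $|X|+\aleph_0$.

If $A\le B$ and $A\le C$, let $B\oplus_AC$ have the vector space $V(B)\oplus_{V(A)}V(C)$, and as stars the disjoint union of $Z(B)$ and $Z(C)$ over $Z(A)$. A combination of vertices of $B$ which lies in $V(C)$ must lie in $V(A)$. Hence $C$ is closed in $B\oplus_AC$, and by symmetry so is $B$. In particular, the amalgam is free if $C$ is free.

## 3. COLOURS

**Definition 3.1.** A *colouring* of a gauge $p$ on $V$ is a sequence of maps $c_m:V\to2^{-m}\mathbb Z$, for $m<\omega$, such that $c_m(0)=0$ and
$$|c_m(v)-p(v)|\le2^{1-m}.$$
The colour $c_m(v)$ is *exact* if $|c_m(v)-p(v)|\le2^{-m}$. The *standard* colour is $2^{-m}\lfloor2^mp(v)\rfloor$; it is exact.

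Let $\operatorname{Col}(V)$ be the space of all colourings of gauges on $V$, with the topology of pointwise convergence. Its basic clopen sets prescribe finitely many colours. The gauge $p=\lim c_m$ depends continuously on $c$, and the colourings of the gauges in a compact set form a compact set.

List all triples $(q,m,t)$ with $q\in\mathbb Q^\times$, $m<\omega$ and $t\in2^{-m}\mathbb Z$ as $(q_k,m_k,t_k)_{k<\omega}$, each occurring infinitely often. Put $\varepsilon_k=2^{-m_k-k}$, and define bounded open intervals
$$O_k=\{s:|q_k^ds-t_k|<2^{-m_k}+\varepsilon_k\},\qquad O'_k=\{s:|q_k^ds-t_k|<2^{-m_k}+\varepsilon_k/2\}.$$

Call $c\in\operatorname{Col}(D_S)$ *feasible* if its gauge extends to a gauge $p$ on $\mathbb Q^S$ with $p(e_k)\in O_k$ for all $k\in S$. By Lemma 1.2, the feasible colourings form an open set.

**Lemma 3.2.** *For the finite non-empty $S\subset\omega$ there are sets $R_S\subseteq\operatorname{Col}(D_S)$ of feasible colourings, each a finite union of basic clopen sets, with the following property. Put $l=\max S$ and $S_0=S\setminus\{l\}$. Then $c\in\operatorname{Col}(D_S)$ lies in $R_S$ whenever*

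- *$S_0=\emptyset$ or $c|_{D_{S_0}}\in R_{S_0}$, and*
- *the gauge of $c$ extends to a gauge $p$ on $\mathbb Q^S$ with $p(e_k)\in\overline{O_k}$ for $k\in S_0$ and $p(e_l)\in\overline{O'_l}$.*

*Proof.* We use induction on $|S|$. The colourings satisfying the two conditions form a compact set $N$, as $N$ is the projection of a compact set of pairs $(c,p)$.

We claim that every $c\in N$ is feasible. This is clear if $S_0=\emptyset$. Otherwise $c|_{D_{S_0}}$ is feasible. Apply Lemma 1.4 to $V=\mathbb Q^S$, $W=D_S$ and the vectors $e_k$ for $k\in S_0$. We get gauges $\tilde p$ arbitrarily close to $p$, agreeing with it on $D_S$, with $\tilde p(e_k)\in O_k$ for $k\in S_0$. Since $p(e_l)\in\overline{O'_l}\subset O_l$, we may also assume $\tilde p(e_l)\in O_l$. This proves the claim.

Now cover $N$ by finitely many basic clopen sets consisting of feasible colourings. □

We fix such sets $R_S$ once and for all.

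**Definition 3.3.** Let $\mathcal K$ be the class of configurations with maps $(c_m)$ satisfying the following conditions.

- **(K1)** The configuration is free, and $c$ is a colouring of a gauge $p$.
- **(K2)** If $k$ is a slot of $z$, then $p(F_k(z))\in\overline{O_k}$.
- **(K3)** If $S$ is a finite non-empty set of slots of $z$, then the pullback of $c$ to $D_S$ along $e_k\mapsto F_k(z)$ lies in $R_S$.
- **(K4)** Every colour $c_m(v)$ is exact or *licensed*. The latter means that $v=q_kF_k(z)$, $m=m_k$ and $c_m(v)=t_k$ for some star $z$ and some slot $k$ of $z$.

By (K2), a licence permits an additional error of at most $\varepsilon_k$. Condition (K3) will ensure that the bounds in (K2) can be made strict simultaneously.

We view a member of $\mathcal K$ as a first-order structure with sorts $Z$ and
$$V_n=\{v:|c_0(v)|\le n\}\qquad(n<\omega).$$
As $|c_0-p|\le2$, a linear combination of variables of given sorts takes its values in a sort which can be specified in advance. So does $F_k$, by (K2). Moreover, each $c_m$ takes its values on $V_n$ in a fixed finite set. The language $L$ has the following symbols:

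- function symbols for $0$, the linear combinations (including the inclusions between sorts), and the $F_k$;
- predicates for $c_m(x)=t$;
- predicates $\Delta_{\pi,j}(x)$, saying that $x$ has at least $j$ decompositions of pattern $\pi$.

Since a vector has finitely many decompositions of each pattern, the $L$-embeddings between members of $\mathcal K$ are exactly the colour-preserving isomorphisms onto closed subconfigurations. A closed subconfiguration of a member of $\mathcal K$ is again in $\mathcal K$, because a licensed vector has a decomposition consisting of the licensing star.

**Lemma 3.4.** *The class $\mathcal K$ is elementary, is closed under unions of chains, and has the amalgamation property.*

*Proof.* The conditions on the vector space and its sorts, the definitions of the $\Delta_{\pi,j}$, freeness and (K3) are first-order. The rest of (K1), and (K2), are closed conditions on the colours of the linear combinations of a finite tuple. In given sorts each of these colours has finitely many possible values, so the conditions are expressed by sets of formulas.

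Given (K2), and since $\varepsilon_k\le2^{-k}$, condition (K4) is equivalent to the following: for all $v,m,n$, either $c_m(v)$ is licensed by a slot $k<n$, or
$$|c_m(v)-p(v)|\le2^{-m}+2^{-n}.$$
The first alternative is a formula and the second is a closed condition. Hence $\mathcal K$ is elementary. Closure under unions of chains is clear.

If $A\le B,C$ in $\mathcal K$, give $B\oplus_AC$ the gauge from Fact 1.3(4). Give the vectors outside $V(B)\cup V(C)$ their standard colours. There are no new stars, so the result lies in $\mathcal K$. □

## 4. THE MODEL COMPLETION

**Definition 4.1.** An extension $A\le B$ in $\mathcal K$ is *open* if the following holds. Whenever $\varphi$ is quantifier-free, $\bar a\in A$ and $B\models\exists\bar x\,\varphi(\bar x,\bar a)$, there is an existential formula $\psi(\bar y)$, true of $\bar a$ in $A$, such that

$(\dagger)$ if $A^*\in\mathcal K$ and $A^*\models\psi(\bar a^*)$, then some $B^*\ge A^*$ in $\mathcal K$ satisfies $\exists\bar x\,\varphi(\bar x,\bar a^*)$.

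A composition of open extensions is open. The next lemma is the main step of the construction.

**Lemma 4.2.** *Suppose $A\le B$ in $\mathcal K$, with $V(B)=V(A)\oplus\mathbb Qe$ and $Z(B)=Z(A)\sqcup\{z\}$, and all vertices of $z$ lie in $e+V(A)$. Then the extension is open.*

*Proof.* Let $B\models\varphi(\bar b,\bar a)$. We may assume that $\varphi$ specifies the colour $c_0$ of each vector in $\bar b$, so that preserving $\varphi$ will preserve their sorts. Let $E$ be the finite set of pairs $(v,m)$ with $v\notin V(A)$ such that $\varphi(\bar b,\bar a)$ mentions $c_m(v)$.

Choose $n$ greater than every $k$ occurring in $\varphi$, whether in a symbol $F_k$ or in the support of a pattern. Take it so large that every inexact colour in $E$ is licensed by a slot below $n$; this is necessarily a slot of $z$. Let $S$ be the set of slots of $z$ below $n$, and put $u_k=F_k(z)$ for $k\in S$.

We first provide licences for the remaining colours in $E$. If $(v,m)\in E$ and $c_m(v)$ is exact, write $v=qu$ with $u\in e+V(A)$. Choose $l\ge n$ with $(q_l,m_l,t_l)=(q,m,c_m(v))$, and put $u_l=u$. Use different $l$ for different pairs, and let $S'$ be the set of chosen indices. Exactness gives $p(u_l)\in O'_l$ for $l\in S'$.

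By (K2), (K3) and Lemma 1.4, there is a gauge $\tilde p$ on $V(B)$ which agrees with $p$ on $V(A)$ and satisfies
$$\tilde p(u_k)\in O_k\quad(k\in S),\qquad\tilde p(u_l)\in O'_l\quad(l\in S').\tag{$*$}$$
If $S$ is empty, we take $\tilde p=p$.

Next, consider a subformula $\Delta_{\pi,j}(v)$ of $\varphi(\bar b,\bar a)$ with $v\notin V(A)$. Call a position $i$ *admissible* if $\pi_i$ is supported in $S$ and
$$v_i:=v-\sum_k\pi_i(k)u_k\in V(A).$$
A $\pi$-decomposition of $v$ must contain $z$. It therefore consists of an admissible position $i$ for $z$, together with a decomposition of $v_i$ in $A$ for the pattern obtained by deleting $\pi_i$. If $\pi$ has length one, the second requirement is read as $v_i=0$.

Choose a finite-dimensional $W\subseteq V(A)$ such that $W\oplus\mathbb Qe$ contains all $u_k$ for $k\in S\cup S'$, the vectors in $\bar a\bar b$, and the values of all vector terms in $\varphi(\bar b,\bar a)$. Let $\bar a'$ list a basis of $W$ and the stars of $A$ occurring in $\bar b$.

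Suppose a finite part of the quantifier-free type of $\bar a\bar a'$ is realized in some $A^*\in\mathcal K$. This gives a linear map $f:W\to V(A^*)$, and images under $f$ for the stars in $\bar a\bar a'$. Extend $f$ to a map $W\oplus\mathbb Qe\to V(A^*)\oplus\mathbb Qe$ by $f(e)=e$. By taking the finite part large enough, we can ensure the following.

(a) The map $f$ sends $\bar a$ to the corresponding tuple $\bar a^*$, and is injective on the values of the terms in $\varphi$. It respects the occurrences in $\varphi$ of the $F_k$ on stars of $A$, and of colours and $\Delta$-predicates on vectors of $W$.

(b) It preserves the number of decompositions of each $v_i$ above for the shortened pattern, and whether $v_i=0$.

(c) It preserves the finitely many colours of vectors of $W$ which witness (K3) for $z$ and the non-empty subsets of $S$.

(d) The pullback along $f$ of the gauge of $A^*$ to $W$ extends to a gauge on $W\oplus\mathbb Qe$ satisfying $(*)$.

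For (d), prescribing finitely many colours makes the pullback as close to $p|_W$ as we wish, and Lemma 1.2 applies at $\tilde p$. Let $\psi(\bar y)$ assert that the chosen finite part is realized over $\bar y$.

Given such $A^*$ and $f$, we construct $B^*$ on $V(A^*)\oplus\mathbb Qe$. The gauge in (d) vanishes on the kernel of $f$, so it induces a gauge on $f(W)\oplus\mathbb Qe$. Amalgamate this with the gauge of $A^*$ by Fact 1.3(4). Add one star $z^*=f(z)$, whose set of slots is $S\cup S'$, with $F_k(z^*)=f(u_k)$. Put $c_m(f(v))=c_m(v)$ for $(v,m)\in E$, and let all other new colours be standard.

A decomposition involving $z^*$ has non-zero $e$-coordinate. So $A^*\le B^*$, and $B^*$ is free. Condition (K2) follows from $(*)$. Every colour prescribed by $E$ is licensed by $z^*$, and hence differs from the gauge by at most $2^{1-m}$. This gives (K1) and (K4).

For (K3), let $Y\subseteq S\cup S'$ be non-empty. If $Y\subseteq S$, use (c). Otherwise $\max Y\in S'$, and (K3) for $Y$ follows by induction on $|Y|$ from $(*)$ and Lemma 3.2. Thus $B^*\in\mathcal K$.

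Finally, the slots of $z^*$ below $n$ are those of $z$. So the above description of decompositions also holds in $B^*$, and by (b) their numbers are unchanged. Together with (a) and the choice of colours, this gives $B^*\models\varphi(f(\bar b),\bar a^*)$. □

**Proposition 4.3.** *Every extension in $\mathcal K$ is open.*

*Proof.* Call $A\le B$ *finite* if $V(B)/V(A)$ is finite-dimensional and $Z(B)\setminus Z(A)$ is finite. We first treat finite extensions, by induction on the dimension.

In dimension zero the new stars have no vertices. Such stars occur in no decomposition and can be added to any member of $\mathcal K$, so the extension is open.

In positive dimension, take $z$ and $\lambda$ as in Lemma 2.2(2). If no star outside $A$ has a vertex, instead add a new star $z$ without vertices to $B$, and take any $\lambda\ne0$ vanishing on $V(A)$. In either case $B^-=(\ker\lambda,\,Z(B)\setminus\{z\})$ satisfies $A\le B^-\le B$. The first extension is open by induction, and the second by Lemma 4.2.

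Now let $A\le B$ be arbitrary, with $B\models\varphi(\bar b,\bar a)$. Let $Y$ be the finite set of stars outside $A$ which occur in $\bar b$, or in a decomposition counted by a $\Delta$-predicate of $\varphi(\bar b,\bar a)$. Let $U$ be spanned by $V(A)$, the vectors in $\bar b$, the values of the vector terms of $\varphi$, and the $F_k(z)$ for $z\in Y$ and $k$ occurring in $\varphi$ or its patterns.

Define $B^\circ$ on $U$ with the restricted colours. Its stars are those of $A$, those of $Y$, and all others having a vertex in $U$. We keep $F_k(z)$ if it lies in $U$, and replace it by $0$ otherwise.

Deleting slots preserves freeness, (K2) and (K3), and every licence for a vector in $U$ survives. So $B^\circ\in\mathcal K$ and $A\le B^\circ$. This extension is finite by Lemma 2.2(2), and $B^\circ\models\varphi(\bar b,\bar a)$ by construction. The finite case now supplies $\psi$. □

**Theorem 4.4.** *The existentially closed members of $\mathcal K$ are the models of a complete theory $T_d$. In a monster model $\mathfrak C$ of $T_d$:*

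1. *every isomorphism between small closed subconfigurations is elementary;*
2. *if $A\le\mathfrak C$ and $A\le B\in\mathcal K$ with $B$ small, then $B$ embeds over $A$ onto a closed subconfiguration of $\mathfrak C$.*

*Proof.* To the axioms of $\mathcal K$ add $\forall\bar y\,[\psi(\bar y)\to\exists\bar x\,\varphi(\bar x,\bar y)]$ for every pair $(\varphi,\psi)$ satisfying $(\dagger)$. Every existentially closed member satisfies these sentences. Conversely, their models are existentially closed by Proposition 4.3.

By Lemma 3.4 we have obtained the model companion of an inductive class with amalgamation, and hence its model completion. This gives (1) and (2). Completeness follows because the zero configuration embeds in every member of $\mathcal K$. □

## 5. SIMPLICITY

We shall use the criterion of Kim and Pillay.

**Fact 5.1.** [KP] *A complete theory is simple if it has an automorphism-invariant independence relation satisfying symmetry, transitivity (in both directions), finite character, extension, local character, and the Independence Theorem over models.*

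For small closed $A\le B,C$ in $\mathfrak C$, put $B\downarrow_AC$ if

- $B\cap C=A$,
- $B+C$ is closed, and
- $V(B)$ and $V(C)$ are orthogonal over $V(A)$.

For arbitrary small sets, $X\downarrow_YX'$ means $\operatorname{cl}(XY)\downarrow_{\operatorname{cl}(Y)}\operatorname{cl}(X'Y)$.

**Theorem 5.2.** *The theory $T_d$ is simple.*

*Proof.* Invariance and symmetry are clear. Finite character holds because all three conditions pass to directed unions. For extension, embed the amalgam $B\oplus_AC$ of Lemma 3.4 over $C$, using Theorem 4.4.

For transitivity, let $A\le B$ and $A\le C\le D$. Suppose $B\downarrow_AD$. We show that $B+C$ is closed. A decomposition of a vector of $B+C$ has its stars in $B+D$. Remove the stars in $B+C$. If any remain, they lie in $D$ but not in $C$, and they decompose a vector in
$$V(D)\cap V(B+C)=V(C),$$
which is impossible. So $B+C$ is closed, and Fact 1.3(2) gives $B\downarrow_AC$ and $B+C\downarrow_CD$. The converse is immediate from the definition and Fact 1.3(2).

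For local character, let $\bar b$ be finite and $C$ closed. By Lemma 2.2(1) there is a countable closed $B$ containing $\bar b$ such that, for every $v\in V(B)$, it contains

- the space $C_v$ from Fact 1.3(3), and
- all stars in decompositions, by stars outside $C$, of elements of $v+V(C)$.

The second condition makes $B+C$ closed. Hence $B\downarrow_{B\cap C}C$, and so $\bar b\downarrow_{B\cap C}C$.

For the Independence Theorem, let $B_1\downarrow_AB_2$ and $X_i\downarrow_AB_i$ for $i=1,2$, where all sets are closed and contain $A$. Identify $X_1$ and $X_2$ with a single structure $X$ by the given isomorphisms over $A$. Form the configuration
$$D=X\oplus_A(B_1+B_2),$$
with the gauge of Fact 1.3(4). By Fact 1.3(2) and uniqueness in Fact 1.3(4), this gauge agrees on $X+B_i$ with that of $X_i+B_i$.

Copy the colours of $X_1+B_1$, $X_2+B_2$ and $B_1+B_2$ to $D$. These spaces meet pairwise in $X$, $B_1$ and $B_2$, where the colours agree. Give all other vectors standard colours. Each star belongs to $X$, $B_1$ or $B_2$, so $D\in\mathcal K$. The three sums are closed in $D$.

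Embed $D$ into $\mathfrak C$ over $B_1+B_2$. By Theorem 4.4(1), the image of $X$ has the type of $X_i$ over $B_i$ for $i=1,2$. It is independent from $B_1+B_2$ over $A$. □

Note that closed sets are definably closed in the sorts of $L$. Indeed, by extension, an element outside a closed set has a different conjugate over it.

## 6. THE GROUPS

Let $V=\bigcup_nV_n$ be the vector space of $\mathfrak C$, and put
$$H=\{v\in V:p(v)=0\}=\{v\in V_2:|c_m(v)|\le2^{1-m}\text{ for all }m\}.$$
This is a subspace of $V$, type-definable over $\emptyset$.

**Lemma 6.1.** *The group $H$ has no proper type-definable subgroup of bounded index, over any small set of parameters.*

*Proof.* Let $N$ be such a subgroup and $h\in H$. Choose a small model $M$ containing $h$ and the parameters of $N$. Extend $M$ to $B=M\oplus\mathbb Qe$, with no new stars, gauge $p(v+qe)=p(v)$, and standard new colours.

The map fixing $M$ and sending $e$ to $e+h$ is an automorphism of $B$. After embedding $B$ over $M$, the elements $e$ and $e+h$ of $H$ have the same type over $M$. They therefore lie in the same coset of $N$, and $h\in N$. □

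**Theorem 6.2.** *There is a countable simple theory with a $\emptyset$-definable abelian group $G$ such that $G^0_A=G$ and $G/G^{00}_A\cong\mathbb R/\mathbb Z$ for every small set $A$. In particular, $G^{00}_A$ is not $\bigcap$-definable.*

*Proof.* Take $d=1$. Every gauge on $\mathbb Q$, with standard colours and no stars, gives a member of $\mathcal K$. So $p:V\to\mathbb R$ is onto. Name a vector $g$ with $p(g)=1$, and put $G=V/\mathbb Zg$.

Every coset of $\mathbb Zg$ meets $V_3$. Two elements of $V_3$ lie in the same coset iff they differ by $ig$ for some integer $i$ with $|i|\le10$. Addition is described in the same way, so $G$ is a definable group.

The gauge induces a surjective homomorphism $G\to\mathbb R/\mathbb Z$. Its kernel is the image of $H$, which is type-definable of bounded index. By Lemma 6.1, this kernel is $G^{00}_A$ for every $A$. The induced bijection $G/G^{00}_A\to\mathbb R/\mathbb Z$ is continuous for the logic topology, and hence a homeomorphism.

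On the other hand, $G$ is divisible and has no proper subgroup of finite index. So $G^0_A=G$, and no proper definable subgroup contains $G^{00}_A$. By compactness, a $\bigcap$-definable subgroup of $G$ is an intersection of definable subgroups of $G$, so $G^{00}_A$ is not $\bigcap$-definable. □

For $d=2$, no definable group contains $H$ at all.

**Theorem 6.3.** *In the simple theory $T_2$ there is no definable injective homomorphism from $H$ into a definable group, even with parameters and imaginaries. The same holds for every type-definable group commensurable with $H$.*

*Proof.* By Lemma 6.1, a type-definable group commensurable with $H$ contains $H$. So it suffices to prove the first assertion.

Suppose $j:H\to G$ is such a map, with $j$ and $G$ defined over a small model $M$. By compactness, $j$ extends to an $M$-definable injection on a definable set $X\supseteq H$, with $j(x+y)=j(x)j(y)$ whenever $x,y,x+y\in X$. Again by compactness, there is $\delta>0$ such that $X$ contains every $v$ with $p(v)\le4\delta$.

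Write $G$ as a quotient of a definable set of real tuples. There is an $M$-definable partial function $\theta$ with the following property: if $x,x'$ represent $h,h'\in G$ and $h^{-1}h'\in j(X)$, then $\theta(x,x')=j^{-1}(h^{-1}h')$.

By Theorem 4.4 there is a closed $A=M\oplus\mathbb Qu\oplus\mathbb Qw$, without new stars, in which $p(u)=p(w)=\delta$ and $u,w$ are orthogonal to each other and to $M$. For $n\ge1$ put $u_n=u+w/n$. The elements $j(u)$ and $j(w/n)$ commute, and $j(w/n)^n=j(w)$. Therefore
$$j(u_n)^n=j(u)^n\,j(w).$$

The configurations $M+\mathbb Qu$ and $M+\mathbb Qu_n$ are closed. By extension, choose a representative $x_n$ of $j(u)^n$, and then a representative $x'_n$ of $j(u_n)^n$, such that $B_n=\operatorname{cl}(M,u,x_n)$ and $B'_n=\operatorname{cl}(M,u_n,x'_n)$ satisfy
$$B_n\downarrow_{M+\mathbb Qu}A,\qquad B'_n\downarrow_{M+\mathbb Qu_n}A+B_n.$$
Then $B_n+B'_n$ is closed, $B_n\cap B'_n=M$, and $\theta(x_n,x'_n)=w$.

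Take a non-principal ultrafilter on the positive integers. Let $B$ and $B'$ be the ultraproducts of the $B_n$ and the $B'_n$, formed sort by sort inside the ultrapower of $\mathfrak C$. A decomposition of a vector of $B+B'$ gives, for almost all $n$, a decomposition of a vector of $B_n+B'_n$. Its stars thus lie in $Z(B)\cup Z(B')$. So $B+B'$ is closed, and hence definably closed.

It follows that $w\in V(B)+V(B')$. Consequently there is $K<\omega$ such that, for almost all $n$,
$$w=b_n+b'_n\quad\text{with }b_n\in V(B_n)\cap V_K\text{ and }b'_n\in V(B'_n).$$
Since $w=nu_n-nu$, we get
$$b_n+nu=nu_n-b'_n\in V(B_n)\cap V(B'_n)=V(M).$$
As $u$ is orthogonal to $M$, this yields $p(b_n)\ge n^2\delta$. But $p\le K+2$ on $V_K$, a contradiction for large $n$. □

## 7. FINITE WEIGHT AND ONE-BASED GROUPS

In this section $T$ is any simple theory, and $G$ is a group type-definable over a model $M$. Types, independence and genericity are over $M$ unless stated otherwise. Let $\kappa:G\to K=G/G^{00}_M$ be the quotient map onto the compact group $K$.

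For a type $q$ in $G$, let $\operatorname{St}(q)$ be the set of $g$ for which there is $x$ such that $x$ and $gx$ realize $q$ and each is independent from $g$.

**Fact 7.1.** [Pi], [W1, Lemma 1.10] *The set $\operatorname{Stab}(q)=\operatorname{St}(q)^2$ is a subgroup type-definable over $M$, and $\operatorname{St}(q)$ contains all its generic elements. If $q$ is generic, then $\operatorname{Stab}(q)=G^{00}_M$.*

The following variant of a result from [PSW] is well known.

**Lemma 7.2.** *If $q_1,q_2,q_3$ are generic types with $\kappa(q_1)\kappa(q_2)=\kappa(q_3)$, then there are independent $a_1\models q_1$ and $a_2\models q_2$ with $a_1a_2\models q_3$.*

*Proof.* Take independent $a_1\models q_1$ and $a_2\models q_2$, put $b=a_1a_2$, and take $c\models q_3$ independent from $b$. Then $cb^{-1}$ is generic in $G^{00}_M$ and independent from $b$, and it lies in $\operatorname{St}(q_1)$. As $a_1$ and $b$ are independent, the Independence Theorem gives $g\equiv_Mcb^{-1}$, independent from $a_1,b$, with $ga_1\models q_1$ and $gb\models q_3$. Replace $a_1$ by $ga_1$. □

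We call $T$ *one-based* if any two tuples are independent over the intersection of their bounded closures.

**Theorem 7.3.** *Let $G$ be definable in a simple theory $T$. Suppose that*

1. *some generic type of $G$ has finite weight, or*
2. *$T$ is one-based.*

*Then every type-definable subgroup of bounded index in $G$ is $\bigcap$-definable.*

*Proof.* We may assume that $M$ contains all relevant parameters. It is enough to show that $K$ is profinite.

(1) Let the generic type $r$ have weight $w$. We first show that if $a_0,\dots,a_w$ are independent generics and $x\in G$, then some $a_ix$ is generic. Take $y\models r$ independent from $\bar a,x$, and put $g=yx^{-1}$. The $a_ig^{-1}$ are independent generics, so one of them is independent from $y$. For that index, $a_ix=(a_ig^{-1})y$ is generic.

For an $M$-definable $U\subseteq G$, put
$$U^\sharp=\{\kappa(q):q\text{ is a generic type containing }U\},\qquad\Omega=U^\sharp(U^\sharp)^{-1}.$$
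Let $\Gamma$ be the compact space of types of independent generic tuples $a_0,\dots,a_w,b_0,\dots,b_w$ with $\kappa(a_i)=1$ and $\kappa(b_i)=\kappa(b_0)$ for all $i$. We claim that, on $\Gamma$,
$$\kappa(b_0)\in\Omega\iff\exists x\bigwedge_{i\le w}(a_ix\in U\wedge b_ix\in U).$$

If $x$ is a witness, then some $a_ix$ and some $b_jx$ are generic. So $\kappa(x)$ and $\kappa(b_0)\kappa(x)$ lie in $U^\sharp$, and $\kappa(b_0)\in\Omega$.

Conversely, let $\kappa(b_0)=\kappa(q')\kappa(q)^{-1}$, where $q,q'$ are generic types containing $U$. By Lemma 7.2, for each $i$ there is $x\models q$ independent from $a_i$ with $a_ix\models q$. Likewise there is $x\models q$ independent from $b_i$ with $b_ix\models q'$. The Independence Theorem gives a common $x$. This proves the claim.

The continuous surjection $\Gamma\to K$ given by $\kappa(b_0)$ is a quotient map, so $\Omega$ is clopen. As $U$ ranges over the $M$-definable supersets of $G^{00}_M$, these sets $\Omega$ form a neighbourhood basis at $1$. Hence $K$ is profinite.

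(2) Suppose $K$ is not profinite. It then maps continuously onto a compact Lie group $\Lambda$ of positive dimension; let $\chi:G\to\Lambda$ be the induced map. Write $|k|$ for the distance from $k$ to $1$ in a bi-invariant Riemannian metric. Small balls are strictly convex, so there is $\rho>0$ such that every $\theta$ with $|\theta|\le\rho$ satisfies
$$|k\theta^4|\le4|\theta|\ \text{ and }\ |k^{-1}\theta^4|\le4|\theta|\quad\Longrightarrow\quad k=1.\tag{$\ddagger$}$$
Indeed, $|\theta^4|=4|\theta|$, and $\theta^4$ is the midpoint of the short geodesic between $k^{-1}\theta^4$ and $k\theta^4$.

Choose an $M$-definable $U\supseteq\ker\chi$ on which $|\chi|\le\rho$. Let $J$ be the union of the $M$-definable sets on which $\chi$ is constant. This is a subgroup containing $G(M)$. As $\chi(U)$ is a neighbourhood of $1$, it is infinite, so by compactness the type-definable set $U\setminus J$ is non-empty. Choose $u\in U\setminus J$ with $|\chi(u)|$ maximal. Put
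$$\theta=\chi(u),\qquad q=\operatorname{tp}(u/M),\qquad S=\operatorname{Stab}(q)\le\ker\chi.$$

We recall the argument from [HP] and [W2] that, if $u'\models q$ is independent from $u$, then $u'u^{-1}$ is independent from $u$. By the Independence Theorem there is a model $N\supseteq M$, independent from $u,u'$ and containing a generic element $g$, such that $u\equiv_Nu'$. By one-basedness, the canonical base of $u'g$ over $N$ is bounded over $M,u'g$, and hence also over $M,ug$. Since $u'g\downarrow_Nug$, we get $u'g\downarrow_{M,ug}g$. Thus $u'u^{-1}\downarrow_{M,ug}u$. As $ug$ is independent from $u,u'$, the assertion follows. By symmetry, $u'u^{-1}\in\operatorname{St}(q)\subseteq S$.

Now choose $u'\models q$ with $\operatorname{tp}(u/Mu')$ finitely satisfiable in $M$, and put $a=u'u^{-1}\in S$. Then $a\notin J$. Otherwise finite satisfiability would give $m\in G(M)$ with $u'm^{-1}\in J$, whereas $u'\notin J$.

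Put $D=U\cap a^{-1}U$, so $u\in D$. If $x\in D$, then $x$ and $ax$ have the same image under $\chi$ and are not both in $J$. Hence $|\chi(x)|\le|\theta|$ on $D$.

Let $E=Du^{-1}$. Take $u''\equiv_{Ma}u$ independent from $u$ over $Ma$. Since $u$ is independent from $a$, the element $u''$ is independent from $a,u$. So $u''u^{-1}$ lies in $E\cap S$, and over $Mau$ it has the same two-sided stratified ranks as $q$. These ranks bound those of $S$, by Fact 7.1. Thus $E$ contains a generic type of $S$ over a model $M'\supseteq Mau$.

By Lemma 7.2 applied to $S$, the set $E^2$ contains all generics of a coset of $S^{00}_{M'}$. So $E^4$ contains a whole coset. By compactness, $S$ is covered by finitely many translates $sE^4$ with $s\in S$. Let $Y$ be their union.

By bi-invariance, $|\chi(y)\theta^4|\le4|\theta|$ for all $y\in Y$. By $(\ddagger)$, the map $\chi$ is trivial on the definable set $Y\cap Y^{-1}\supseteq S$. By compactness it is then trivial on an $M$-definable superset of $S$. Hence $S\subseteq J$, contradicting $a\notin J$. □

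Types in a supersimple theory have finite weight, so part (1) extends the bounded index case of [W1, Theorem 4.4]. The proof does not cover subgroups of unbounded index.

**Question 7.4.** *Is every type-definable group $\bigcap$-definable in a simple theory which is low, or one-based, or in which all types have finite weight?*

**Question 7.5.** *Can $G/G^{00}_A$ be connected and non-abelian for a group $G$ definable in a simple theory?*
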